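\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{constr}[theorem]{Construction}
\newtheorem{notat}[theorem]{Notation}
\newtheorem{hyp}[theorem]{Hypothesis}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mc}{\mathcal}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\coker}{\operatorname{coker}}

\begin{document}

\title[Sweeping families of rational curves]
{The second Chern character and the Kodaira dimension of sweeping families of rational curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Inequalities among divisor classes on families of genus $0$ maps are
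established, with no hypothesis on singularities. They show that on any
Fano manifold with sufficiently negative second Chern character, the
spaces of free rational curves are of general type, and so are all their
sweeping subvarieties of large dimension. On every smooth Fano
hypersurface of degree at least $\frac45(N+1)$ in $\PP^N$, a uniruled
sweeping family of rational curves of degree $e$ has dimension
$O(e\sqrt N+N)$.
\end{abstract}

\maketitle

\section{Statement of results}

\noindent
Let $X\subset\PP^N$ be a complex Fano manifold of dimension $n\geq3$
with $-K_X\sim iH$, where $H$ is the hyperplane class. An irreducible
closed subvariety $Z$ of the coarse Kontsevich space
$\overline M_{0,0}(X,e)$ is \emph{sweeping} if its general point is a map
$u:\PP^1\to X$ birational to its image, and these curves cover a dense
subset of $X$. Then $u$ is free, so $Z$ lies in a unique irreducible
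component, of dimension $ie+n-3$. If $X$ is unirational, some sweeping
subvariety is uniruled. Following a suggestion of Koll\'ar, Starr
proposed to find non-unirational Fano manifolds by showing that none is,
the components being the first case, \cite{St}.

\medskip\noindent
The formula of de Jong and Starr for the virtual canonical bundle,
\cite{dJS}, suggests that the components are of general type when
$\ch_2=\ch_2(T_X)$ is negative and $i$ is not too small. But the formula
does not control their singularities, and it says nothing about
subvarieties. This paper gets around both difficulties.

\begin{defn}
A codimension $2$ class $\theta$ on $X$ is \emph{negative} if for some
$\epsilon>0$, $\theta+\epsilon H^2$ has degree $\leq0$ on every surface.
For an integer $k\geq1$, $X$ \emph{satisfies} $(\mathrm N_k)$ if there is
a nef vector bundle $\mc E$ on $X$ such that for every morphism $f$ from
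a smooth variety to $X$, $\coker(df)\otimes f^*\OO(k)$ is a quotient of
$f^*\mc E$.
\end{defn}

\noindent
Every $X$ with $i<n$ satisfies $(\mathrm N_{n-i})$, and a very general
complete intersection in a homogeneous space satisfies $(\mathrm N_1)$,
cf.\ Lemma~\ref{lem-Nk}. In the next three theorems $X$ satisfies
$(\mathrm N_k)$. The first is the main result.

\begin{theorem}\label{thm-sub}
Let $Z\subset\overline M_{0,0}(X,e)$ be sweeping, of codimension $q$ in
its component. Then $Z$ is of general type in each of these cases:
\begin{enumerate}
\item[(i)] $2\ch_2+i(2i+3k)H^2$ is negative and
$\dim Z\geq16e\sqrt{N+1}+4(N+1)$,
\item[(ii)] $2\ch_2+i(2k+1+2q/e)H^2$ is negative and $4q\leq(i-2k-8)e$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm-comp}
Assume $2\ch_2+ikH^2$ is negative. If $i\geq5$ and $e\geq5$, or if
$i\geq8$, then every sweeping component of $\overline M_{0,0}(X,e)$ is of
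general type.
\end{theorem}

\noindent
For $k=n-i$ the assumption is purely numerical: it says that
$n\,c_1(X)H-2c_2(X)$ is negative. For small index, call a sweeping
component \emph{primitive} if the evaluation map from its universal curve
to $X$ has irreducible general fiber (cf.\ \cite{Ko} for the existence of
such families).

\begin{theorem}\label{thm-small}
Assume $i\leq4\leq n$, $\operatorname{Pic}(X)=\mathbb ZH$ and $T_X$ is
semistable. Put $c=\frac32(k+3)$ if $i=1$ and $c=\frac32(4-i)$ otherwise.
If $2\ch_2+(ik+c)H^2$ is negative, then every primitive component of
sufficiently large degree is of general type.
\end{theorem}

\begin{cor}\label{cor-hyp}
Let $X\subset\PP^N$ be any smooth hypersurface of degree $d\geq4$, with
$(N+1)/2<d\leq N$.
\begin{enumerate}
\item[(i)] If $d\geq\frac45(N+1)$, every sweeping subvariety of dimension
at least $16e\sqrt{N+1}+4(N+1)$ is of general type.
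\item[(ii)] If $d\leq N-4$, every sweeping component of degree $e\geq5$
is of general type.
\item[(iii)] Every primitive component of sufficiently large degree is of
general type. This includes every smooth quartic threefold.
\end{enumerate}
\end{cor}

\noindent
For $d\approx\frac45N$ the components have dimension about $eN/5$. So for
large $N$ and $e$, a uniruled sweeping subvariety has at most a fraction
$O(N^{-1/2})$ of that dimension. The next corollary shows that the
inequality in Theorem~\ref{thm-comp} is sharp for a statement about all
degrees.

\begin{cor}\label{cor-ci}
Let $X\subset\PP^N$ be a very general complete intersection of
multidegree $(d_j)$ and index $i\geq8$. The sweeping components of all
degrees are of general type if and only if $\sum d_j(d_j+1)>2(N+1)$.
\end{cor}

\noindent
No Fano manifold is proved here to be non-unirational.
Theorem~\ref{thm-sub} leaves open the sweeping families of small
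dimension, and its case (i) has content only when $i>16\sqrt{N+1}$.

\medskip\noindent
The earlier results concern hypersurfaces. Starr proved that the
Kontsevich stack of a general hypersurface has canonical singularities if
$d+e\leq N$, \cite{St}. Glas and Hase-Liu obtain terminal singularities
when $N$ is large compared to $d$, \cite{GH}. The closest work is that of
Beheshti, \cite{Be}: the sweeping components are not uniruled for every
smooth $X$ with $(N+1)/2\leq d\leq N-3$, and for general $X$ if, roughly,
$d\geq e\sqrt N$. She asked about $d=N-1,N$ and about the range
$d^2+d\geq2N+2$. Beheshti and Riedl asked about pluricanonical forms when
$d\geq(N+1)/2$, \cite{BR1}. Proper subvarieties were treated for bounded
$e$ in \cite{BS} and \cite{BR1}.

\medskip\noindent
The study of Euler characteristics of twisted normal sheaves comes from
\cite{Be}. Lemma~\ref{lem-tors} and Proposition~\ref{prop-I} adapt an
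idea of \cite{BR2}, where rational surfaces in very general hypersurfaces
are excluded \emph{assuming} a bound on $H\cdot K/H^2$. The main new
step, Proposition~\ref{prop-II}, \emph{proves} such a bound for every
large family. Sections~\ref{sec-model} and \ref{sec-deg} set up a degree
on a resolution of $Z$. Section~\ref{sec-local} extends the relations of
\cite{dJS} to families with nonreduced fibers, and
Section~\ref{sec-ineq} proves the inequalities.

\section{Regular models}\label{sec-model}

\noindent
Fix a sweeping $Z$ and a smooth projective variety $W$ birational to $Z$.
Divisor classes on $W$ are determined in codimension $1$. So in every
construction over $W$, closed subsets of codimension $\geq2$ and their
preimages are deleted without comment.

\begin{constr}
Normalize the closure in $W\times X$ of the family of image curves. Over
the generic point of each divisor of $W$, take the minimal resolution of
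the resulting $2$-dimensional scheme. This gives a smooth variety $\mc C$
with a flat, proper morphism $\pi:\mc C\to W$ and a dominant morphism
$f:\mc C\to X$. The general fiber $C$ is $\PP^1$, and no $(-1)$-curve in
a fiber is contracted by $f$. Special fibers may be nonreduced. Allowing
this is what gives results for the coarse space rather than the stack.
\end{constr}

\begin{lem}\label{lem-cover}
There is a finite, flat cover $B\to W$, with $B$ smooth and connected,
such that $S=\mc C\times_WB$ is smooth, has generic fiber $\PP^1$, and is
obtained from a $\PP^1$-bundle over $B$ by blowing up successively smooth
centers mapping isomorphically to prime divisors $D_\nu\subset B$. Let
$E_\nu$ be the total transforms of the exceptional divisors, and write
$f^*H$ as a pullback from the $\PP^1$-bundle minus $\sum m_\nu E_\nu$.
The bundle can be chosen so that $1\leq m_\nu\leq e/2$ for all $\nu$.
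\end{lem}

\begin{proof}
Only finitely many divisors $D\subset W$ carry singular fibers. By Lang's
theorem the generic conic has a point over an unramified extension of the
completion at $D$. Enlarge this extension so that every component of the
special fiber is a $\PP^1$ over the residue field. By weak approximation
and Krasner's lemma there is a finite extension of $\mathbb C(W)$,
unramified at each $D$, whose completions contain these local extensions.
By weak approximation again, some line meets the conic in two rational
points over each of these completions. Adjoin a point of intersection,
and let $B$ be the normalization of $W$ in the resulting field.

Since $K_S$ has degree $-2$ on a fiber, the $(-1)$-curves in a singular
fiber have total multiplicity $\geq2$. So one of them has $H$-degree $m$
with $1\leq m\leq e/2$. Contract it. The pushforward of $H$ is relatively
nef, and is positive on the components through the new point. Hence it is
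positive on every $(-1)$-curve, and the process can be repeated.
\end{proof}

\medskip\noindent
Write $\pi,f,H$ also for the corresponding objects on $S$, and write
$\omega$ for the relative canonical class. Sheaves pulled back to $B$ or
$S$ keep their names. Define
$$
\mc N=\coker(T_{\mc C}\to\pi^*T_W\oplus f^*T_X),\qquad
\mc N'=\operatorname{im}(\pi^*T_W\to\mc N),\qquad \mc T=\mc N/\mc N'.
$$
Then $\mc N|_C$ is the normal sheaf $N_u$. The Kodaira--Spencer map
$T_W\to\pi_*\mc N$ is injective, with cokernel of rank $q$. The sheaf
$\mc T=\coker(df)$ is torsion because $f$ is dominant. Denote by $V$ its
associated effective divisor, so that $c_1(\mc N)=c_1(\mc N')+V$.

\section{The degree $\lambda$}\label{sec-deg}

\noindent
A movable curve class on $W$ defines slopes and Harder--Narasimhan
filtrations, and $\mu_{\min}$ is additive for tensor products,
\cite{GKP}.

\begin{lem}\label{lem-gamma}
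If $W$ is not of general type, there is a nonzero movable class $\gamma$
for which $\mu_{\min}(T_W)\geq0$.
\end{lem}

\begin{proof}
If $W$ is uniruled, take the class of a free rational curve. Otherwise
$K_W$ lies on the boundary of the pseudoeffective cone, which is dual to
the movable cone, \cite{BDPP}. So $K_W\cdot\gamma=0$ for some movable
$\gamma\neq0$. When $K_W$ is pseudoeffective, every torsion-free quotient
of $\Omega_W$ has pseudoeffective determinant, \cite{CP}. Thus $T_W$ is
$\gamma$-semistable of slope $0$.
\end{proof}

\begin{hyp}\label{hyp}
Until the end of Section~\ref{sec-ineq}, $X$ satisfies $(\mathrm N_k)$,
$W$ is not of general type, and $\gamma$ is as in Lemma~\ref{lem-gamma}.
\end{hyp}

\begin{notat}
The \emph{degree} of a divisor class on $B$ is the intersection of its
pushforward with $\gamma$, divided by $\deg(B/W)$. Effective classes have
degree $\geq0$. A codimension $2$ class $\theta$ on $S$ or on $X$, e.g.,
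a product $L\cdot L'$, stands in numerical formulas for $\deg\pi_*\theta$,
resp.\ $\deg\pi_*f^*\theta$. For a coherent sheaf $\mc F$ on $S$, define
$\lambda(\mc F)=\deg\det R\pi_*\mc F$. Finally put
$$
h=H\cdot H,\quad \delta_\nu=\deg D_\nu,\quad \tau_\nu=m_\nu/e,\quad
\Delta=\sum\delta_\nu,\quad \Theta=\sum m_\nu(1-\tau_\nu)\delta_\nu .
$$
\end{notat}

\noindent
Note that $(1-\frac1e)\Delta\leq\Theta$, and $\Delta=0$ if $e=1$. So
always $\Delta\leq2\Theta$. Because $\lambda(\OO_S)=0$,
Grothendieck--Riemann--Roch gives
\begin{equation}\label{eq-GRR}
\lambda(\mc F)=\ch_2(\mc F)-\tfrac12c_1(\mc F)\cdot\omega .
\end{equation}

\begin{lem}\label{lem-pos}
\begin{enumerate}
\item[(i)] $h>0$, and every negative class on $X$ has degree $<0$.
\item[(ii)] Let $U$ be a torsion-free sheaf on $W$ with
$\mu_{\min}(U)\geq\mu$, and let $\pi^*U\to\mc Q$ be a generically
surjective map of sheaves on $S$. Then
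$H\cdot c_1(\mc Q)\geq e\mu\rk\mc Q$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The class $\pi_*H^2$ defines the Chow map of $W$, which is
generically injective. So this class is big. Suppose
$-\theta-\epsilon H^2$ is nonnegative on surfaces. On a modification of
$W$ over which the family of image curves is flat, it gives a nef divisor
class. The pushforward of that class to $W$ is pseudoeffective.

(ii) Let $\rho=\rk\mc Q$. Then $c_1(\mc Q)$ is the sum of an effective
divisor and a line bundle $L$ receiving a nonzero map from
$\pi^*\bigwedge^\rho U$. Restrict to a general $\Gamma\in|H|$, which has
degree $t=e\deg(B/W)$ over $W$, and take the norm. This gives a nonzero
map $U^{\otimes\rho t}\to\operatorname{Nm}(L|_\Gamma)$. So the target has
degree $\geq\rho t\mu$.
\end{proof}

\medskip\noindent
Let $\mc F$ be torsion-free on $S$, with
$\mc F|_C=\bigoplus\OO(a_\alpha)$ and $a_1\geq a_2\geq\dots$. A
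\emph{splitting flag} is the filtration $\mc F_1\subset\mc F_2\subset\dots$
obtained by saturating the partial sums of such a decomposition of the
generic fiber. Each $\mc F_\alpha/\mc F_{\alpha-1}$ is a subsheaf of a
line bundle $L_\alpha$ of relative degree $a_\alpha$, with quotient
supported in codimension $2$. Therefore
\begin{equation}\label{eq-flag}
c_1(\mc F)=\sum L_\alpha,\qquad \lambda(\mc F)\leq\sum\lambda(L_\alpha),
\qquad 2\ch_2(\mc F)\leq\sum L_\alpha\cdot L_\alpha .
\end{equation}

\section{Local computations}\label{sec-local}

\subsection{Computation of $\lambda$ for line bundles}
For a line bundle $L$ on $S$ of relative degree $a$, define
$$
z(L)=\frac2e\,H\cdot L-\frac a{e^2}\,h .
$$
This is additive in $L$. For $t\in\mathbb R$ with fractional part
$\{t\}$, put $\langle t\rangle=\{t\}(1-\{t\})$. For an integer $a\geq0$
and $0<\tau\leq\frac12$, put
$$
g(a,\tau)=1-\frac{\langle(a+1)\tau\rangle}{(a+1)\tau(1-\tau)} .
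$$

\begin{lem}\label{lem-line}
One has $H\cdot\omega=\Theta-h/e$ and $\omega\cdot\omega=-\Delta$. Let
$L$ have relative degree $a$, and let $-d_\nu\in\mathbb Z$ be the
coefficient of $E_\nu$ in $L$.
\begin{enumerate}
\item[(i)] $L\cdot L=a\,z(L)-\sum(d_\nu-a\tau_\nu)^2\delta_\nu$.
\item[(ii)] If $a\geq0$, then
$\frac2{a+1}\lambda(L)\leq z(L)-\sum\tau_\nu(1-\tau_\nu)g(a,\tau_\nu)\delta_\nu$.
In particular, if $a=0$ then $\lambda(L)\leq H\cdot L/e$.
\item[(iii)] If $a=-b<0$, then
$\lambda(L)\leq\frac{b-1}e(\Theta-H\cdot L)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\zeta$ be half the relative anticanonical class of the
$\PP^1$-bundle, so $\omega=-2\zeta+\sum E_\nu$. Write
$L=a\zeta+\pi^*\xi-\sum d_\nu E_\nu$ and $x=\deg\xi$. For two such
classes,
$$
L\cdot L'=ax'+a'x-\sum d_\nu d'_\nu\delta_\nu .
$$
This gives the first two formulas, the formula
$z(L)=2x-\sum(2d_\nu\tau_\nu-a\tau_\nu^2)\delta_\nu$, and (i). With
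$p=a+1$, \eqref{eq-GRR} gives
\begin{align*}
2\lambda(L)&=2px-\sum d_\nu(d_\nu+1)\delta_\nu\\
&=p\,z(L)-\sum\big[(d_\nu-p\tau_\nu)(d_\nu+1-p\tau_\nu)
+p\tau_\nu(1-\tau_\nu)\big]\delta_\nu .
\end{align*}
For every integer $d$, $(d-t)(d+1-t)\geq-\langle t\rangle$. This proves
(ii). The function $\langle t\rangle$ is even and subadditive, so
$\langle p\tau\rangle\leq|p|\tau(1-\tau)$. In case (iii) the bracket is
therefore at least $-2(b-1)\tau_\nu(1-\tau_\nu)$. Since also
$z(L)\geq\frac2eH\cdot L$, (iii) follows.
\end{proof}

\begin{lem}\label{lem-g}
$g(a,m/e)\geq\frac23\min(1,a/e)$ for $1\leq m\leq e/2$.
\end{lem}

\begin{proof}
Put $p=a+1$ and $\tau=m/e$. If $p\tau\leq1$, then
$g=a\tau/(1-\tau)\geq a/e$. Otherwise $p\geq3$. If $p\geq4$, then
$p\tau(1-\tau)\geq1-\frac1p\geq\frac34$ and
$\langle p\tau\rangle\leq\frac14$. If $p=3$, then
$p\tau(1-\tau)=(2+\langle p\tau\rangle)/3\geq3\langle p\tau\rangle$. In
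both cases $g\geq\frac23$.
\end{proof}

\subsection{Computation of $\lambda$ for the normal sheaf}
For prestable families, the next lemma is the formula of \cite{dJS} for
the virtual canonical bundle.

\begin{lem}\label{lem-N}
The virtual bundle $T_\pi=T_S-\pi^*T_B$ has $\lambda(T_\pi)=-2\Delta$.
Moreover
$$
2\lambda(\mc N)=2\ch_2+\frac ie\,h+4\Delta-i\Theta,
$$
$$
e\,z(c_1(\mc N))=ih+2\Theta,\qquad H\cdot c_1(\mc N)\leq ih+\Theta .
$$
\end{lem}

\begin{proof}
Riemann--Roch for $\OO_S$ gives $c_2(T_\pi)=-\omega\cdot\omega=\Delta$.
So $\ch_2(T_\pi)=-\frac32\Delta$, and $\lambda(T_\pi)=-2\Delta$ by
\eqref{eq-GRR}. In K-theory $\mc N=f^*T_X-T_\pi$, so
$c_1(\mc N)=iH+\omega$. Now apply \eqref{eq-GRR} and
Lemma~\ref{lem-line}.
\end{proof}

\section{Some divisor class inequalities}\label{sec-ineq}

\subsection{Quotient sheaves}

\begin{lem}\label{lem-ker}
Let $U$ be torsion-free on $W$ with $\mu_{\min}(U)\geq-\mu$, and let
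$\mc G$ be a quotient of $\pi^*U$ on $S$. Assume that $U\to\pi_*\mc G$ is
injective, with cokernel of rank $c$. Then
$$
\lambda(\mc G)\geq-\mu\,h^0(\mc G|_C)
-\frac ce\big(H\cdot c_1(\mc G)+e\mu\rk\mc G+\Theta\big).
$$
\end{lem}

\begin{proof}
Take a splitting flag of $\mc K=\ker(\pi^*U\to\mc G)$. Its relative
degrees $-b_\alpha$ satisfy $1\leq b_1\leq b_2\leq\dots$ and
$\sum(b_\alpha-1)=h^1(\mc K|_C)=c$. Put
$P=H\cdot c_1(\mc G)+e\mu\rk\mc G$ and $t_\alpha=H\cdot L_\alpha+e\mu$.
Lemma~\ref{lem-pos}(ii), applied to $\mc G$ and to $\pi^*U/\mc K_j$,
gives $P\geq0$ and $\sum_{\alpha>j}t_\alpha\geq-P$ for all $j\geq0$.
Summing by parts, $\sum(b_\alpha-1)t_\alpha\geq-cP$. By \eqref{eq-flag}
and Lemma~\ref{lem-line}(iii),
$$
\lambda(\mc K)\leq\sum\frac{b_\alpha-1}e(\Theta+e\mu-t_\alpha)
\leq c\mu+\frac ce(P+\Theta).
$$
Finally $\lambda(\mc G)=\deg U-\lambda(\mc K)$, where
$\deg U\geq-\mu\rk U$ and $\rk U+c=h^0(\mc G|_C)$.
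\end{proof}

\begin{lem}\label{lem-tors}
There are effective divisors $V_j$ on $S$ with $\sum V_j=V$ and
$$
\lambda(\mc T)\geq-k\,H\cdot V+\sum_j\lambda(\OO_{V_j}).
$$
\end{lem}

\begin{proof}
Let $\Gamma\subset S$ be a prime divisor, $\mc F$ a quotient of
$f^*\mc E|_\Gamma$ of rank $\rho$, and $L$ a line bundle. The first claim
is
\begin{equation}\label{eq-nef}
\lambda(\mc F\otimes L)\geq\rho\,\lambda(L|_\Gamma).
\end{equation}
If $\Gamma$ is vertical, its generic fiber is $\PP^1$. There $\mc F$ is a
sum of a torsion sheaf and of line bundles of degree $\geq0$, so
\eqref{eq-nef} holds.

If $\Gamma$ is horizontal, let $\widetilde\Gamma$ be its normalization,
and let $\widetilde{\mc F}$ be the pullback of $\mc F$ modulo torsion.
Over each codimension $1$ point of $B$, $\rho$ general local sections of
$\mc F$ form a basis of $\widetilde{\mc F}$. So the cokernel of
$\mc F\to\widetilde{\mc F}$ has at most $\rho$ times the length of
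$\OO_{\widetilde\Gamma}/\OO_\Gamma$. Hence
$$
\lambda(\mc F\otimes L)-\rho\lambda(L|_\Gamma)\geq
\lambda(\widetilde{\mc F}\otimes L)-\rho\lambda(L|_{\widetilde\Gamma})
=\deg\pi_*c_1(\widetilde{\mc F}).
$$
On a projective model of $\widetilde\Gamma$, $\widetilde{\mc F}$ extends
to a locally free quotient of the pullback of $\mc E$. Its determinant is
nef, and so has pseudoeffective pushforward to $W$. This proves
\eqref{eq-nef}.

For a prime divisor $\Gamma$ and $t\geq1$, let $\rho(\Gamma,t)$ be the
rank on $\Gamma$ of $I_\Gamma^{t-1}\mc T/I_\Gamma^t\mc T$. It is
nonincreasing in $t$. List the pairs $(\Gamma_l,t_l)$ with
$\rho_l=\rho(\Gamma_l,t_l)>0$ by decreasing $\rho$, and by increasing $t$
in case of ties. Put $Y_l=\Gamma_1+\dots+\Gamma_l$. By $(\mathrm N_k)$,
$I_{Y_{l-1}}\mc T(kH)/I_{Y_l}\mc T(kH)$ is a quotient of
$f^*\mc E(-Y_{l-1})|_{\Gamma_l}$, and it has rank $\rho_l$. The last
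subsheaf in this filtration is supported in codimension $2$, so it has
$\lambda\geq0$. The divisor $V_j=\sum_{\rho_l\geq j}\Gamma_l$ is one of
the $Y_l$. Thus \eqref{eq-nef} gives
$$
\lambda(\mc T)+k\,H\cdot V=\lambda(\mc T(kH))\geq
\sum_l\rho_l\,\lambda(\OO_{\Gamma_l}(-Y_{l-1}))=\sum_j\lambda(\OO_{V_j}).
\qedhere
$$
\end{proof}

\subsection{Sweeping subvarieties}
The next two propositions bound $\Theta/h$ from opposite sides.

\begin{prop}\label{prop-I}
With $\kappa=q/e$,
$$
-2\ch_2\leq i(2k+1+2\kappa)\,h+(8+2k+4\kappa-i)\,\Theta .
$$
\end{prop}

\begin{proof}
Let $v$ and $v_j$ be the relative degrees of $V$ and $V_j$. Since
$H^1(\mc N'|_C)=0$, the cokernel of $T_W\to\pi_*\mc N'$ has rank $q-v$.
Lemma~\ref{lem-ker} with $\mu=0$ gives
$$
\lambda(\mc N')\geq-\frac{q-v}e\big(H\cdot c_1(\mc N')+\Theta\big),\qquad
\lambda(\OO_{V_j})\geq-\frac{v_j}e(H\cdot V_j+\Theta).
$$
For the second inequality take $U=\OO_W$ if $v_j>0$; it is clear if
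$v_j=0$. The numbers $H\cdot c_1(\mc N')$ and $H\cdot V_j$ are
nonnegative, and their sum is $H\cdot c_1(\mc N)\leq ih+\Theta$. By
Lemma~\ref{lem-tors},
$$
\lambda(\mc N)=\lambda(\mc N')+\lambda(\mc T)\geq
-(k+\kappa)(ih+\Theta)-\kappa\Theta .
$$
Now use Lemma~\ref{lem-N} and $\Delta\leq2\Theta$.
\end{proof}

\begin{prop}\label{prop-II}
Put $s=N+1$. If $w=\dim W\geq16e\sqrt s+4s$, then
$\Theta\leq6\sqrt s\,h$.
\end{prop}

\begin{proof}
The tangent sheaf of $W$ will give a large, not very negative subsheaf of
$\mc H=\pi_*\OO_{\mc C}(H)$. Its powers fill most of $\pi_*\OO(jH)$,
whose degree is very negative if $\Theta/h$ is large. Note first that
$w\leq ie+n-3$, $n<s$ and $i\leq s$. So $\sqrt s>16$ and $e\geq4$.

\medskip\noindent
\textbf{Step 1.} Let $\mc N_\PP\supset\mc N$ be defined like $\mc N$,
with $\PP^N$ in place of $X$. The Euler sequence gives a generically
surjective map $\phi:\mc H^{\oplus s}\to\pi_*\mc N_\PP$, whose kernel has
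rank $4$. Both $\OO(H)$ and $\mc N_\PP$ have $R^1\pi_*=0$, so
$$
\deg\ker\phi-\deg\coker\phi=s\lambda(H)-\lambda(\mc N_\PP)
=\lambda(T_\pi)=-2\Delta .
$$
Let $\widehat T=\phi^{-1}(T_W)$, which has rank $w+4$. Since
$\deg T_W\geq0$ and $T_W/\phi(\widehat T)$ embeds in the torsion sheaf
$\coker\phi$,
\begin{equation}\label{eq-That}
\deg\widehat T\geq-2\Delta .
\end{equation}

\medskip\noindent
\textbf{Step 2.} Put $\mu=h/e+4\Delta/w>0$. Let $U\subset\mc H$ be the
part of the Harder--Narasimhan filtration with slopes $\geq-\mu$, and let
$r=\rk U$. Lemma~\ref{lem-pos}(ii), applied to the maximal destabilizing
subsheaf, gives $\mu_{\max}(\mc H)\leq h/e$. So
$\widehat T\cap U^{\oplus s}$ has slope $\leq h/e$, while the image of
$\widehat T$ in $(\mc H/U)^{\oplus s}$ has slope $\leq-\mu$. If
$sr\leq w/2$, it follows that
$$
\deg\widehat T\leq\frac w2\cdot\frac he-\Big(\frac w2+4\Big)\mu<-2\Delta,
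$$
contradicting \eqref{eq-That}. Therefore $r-2\geq8e/\sqrt s$.

\medskip\noindent
\textbf{Step 3.} The sheaf $U$ contains the linear forms on $\PP^N$. So
it generates $\OO(H)$, and it maps $C$ birationally onto a nondegenerate
curve of degree $e$ in $\PP^{r-1}$. Let $U_j$ be the image of
$U^{\otimes j}$ in $\pi_*\OO(jH)$. Then $\mu_{\min}(U_j)\geq-j\mu$.
Castelnuovo's lemma, \cite[III.2]{ACGH}, states that
$\rk U_l-\rk U_{l-1}\geq\min(e,l(r-2)+1)$. So $U_j$ has corank at most
$$
\sum_{l\geq1}\max(0,e-l(r-2))\leq\frac{e^2}{2(r-2)}\leq\frac{e\sqrt s}{16}.
$$
Take $j=\lceil\sqrt s/4\rceil$. Then $4\leq j\leq\frac5{16}\sqrt s$, and
the corank is at most $je/4$. By Lemma~\ref{lem-ker},
$$
\lambda(jH)\geq-j\mu(je+1)-\frac j4(jh+je\mu+\Theta).
$$
On the other hand $2\lambda(jH)=j(j+\frac1e)h-j\Theta$. Since
$\frac1e\leq\frac j{16}$, this gives
$$
\tfrac12\Theta\leq\tfrac{25}{16}jh+\tfrac{21}8je\mu .
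$$
Also $\Delta\leq\frac43\Theta$, so $e\mu\leq h+\Theta/(3\sqrt s)$. Hence
$\frac12\Theta\leq\frac{335}{256}\sqrt s\,h+\frac{35}{128}\Theta$, i.e.,
$\Theta\leq\frac{335}{58}\sqrt s\,h$.
\end{proof}

\subsection{Sweeping components}
Assume now that $q=0$. Then $N_u$ is locally free. Indeed, torsion
sections would give a nonzero local vector field on $W$ along whose
trajectories the image curve is constant. Write
$N_u=\bigoplus_{\alpha=1}^{n-1}\OO(a_\alpha)$, with
$a_1\geq a_2\geq\dots\geq0$ and $\sum a_\alpha=ie-2$. Define
$k'=k-\frac1e$ and
$$
G(m)=\sum_\alpha g(a_\alpha,m/e),\qquad
b(m)=4-m\Big(1-\frac me\Big)\big(i+k'(G(m)-2)\big).
$$

\begin{prop}\label{prop-comp}
$0\leq2\ch_2+ikh+\sum_\nu b(m_\nu)\delta_\nu$.
\end{prop}

\begin{proof}
Here $V$ is vertical. By Lemma~\ref{lem-line}(ii),
$\lambda(\OO_{V_j})=-\lambda(-V_j)\geq H\cdot V_j/e$. So
Lemma~\ref{lem-tors} gives
$2\lambda(\mc T)\geq-2k'H\cdot V=-k'e\,z(V)$.

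Let $\mc Q$ be a quotient of $\mc N'$ on $\mc C$ such that
$H^0(N_u)\to H^0(\mc Q|_C)$ is surjective. Then $R^1\pi_*\mc Q=0$ and
$T_W\to\pi_*\mc Q$ is generically surjective, so $\lambda(\mc Q)\geq0$.
This applies to $\mc N'$ itself.

Take a splitting flag of $\mc G=\mc N'/\text{torsion}$. If $j=0$ or
$a_j>a_{j+1}$, then $\mc G/\mc G_j$ descends to $\mc C$ and is such a
quotient. So $\sum_{\alpha>j}\lambda(L_\alpha)\geq0$ for these $j$. The
weights $1/(a_\alpha+1)$ are nondecreasing and jump only at these $j$.
Summing by parts, $\sum\lambda(L_\alpha)/(a_\alpha+1)\geq0$. By
Lemma~\ref{lem-line}(ii),
$$
e\,z(c_1(\mc G))\geq\sum m_\nu(1-\tau_\nu)G(m_\nu)\delta_\nu .
$$
The torsion of $\mc N'$ is vertical, so
$z(V)\leq z(c_1(\mc N))-z(c_1(\mc G))$. Thus
$$
0\leq2\lambda(\mc N')\leq2\lambda(\mc N)
+k'\Big(ih+2\Theta-\sum m_\nu(1-\tau_\nu)G(m_\nu)\delta_\nu\Big).
$$
Substitute the value of $\lambda(\mc N)$ from Lemma~\ref{lem-N}.
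\end{proof}

\medskip\noindent
For small index a few of the $b(m)$ are positive, and the corresponding
numbers $\Delta_m=\sum_{m_\nu=m}\delta_\nu$ have to be bounded. Part (i)
below is the Grauert--M\"ulich theorem, cf.\ \cite{PRT}.

\begin{lem}\label{lem-GM}
Assume $\operatorname{Pic}(X)=\mathbb ZH$ and $Z$ is a primitive
component.
\begin{enumerate}
\item[(i)] If $\mc F$ is a semistable bundle on $X$, consecutive degrees
in the splitting of $u^*\mc F$ differ by at most $1$.
\item[(ii)] Fix a basepoint free subsystem of $|H|$ of dimension $r$, an
integer $m_0$ and $\epsilon>0$. Let $\overline m\in[0,r)$ be the residue
of $m$ modulo $r$. If $e$ is large in terms of $r,m_0,\epsilon$, then
$$
\sum_{m\leq m_0}\overline m(r-\overline m)\Delta_m\leq(r+1+\epsilon)h .
$$
\end{enumerate}
\end{lem}

\begin{proof}
(i) A gap $\geq2$ defines a subbundle $\mc F'\subset f^*\mc F$ near $C$.
The restriction of $T_{\mc C/X}$ to $C$ is the kernel of
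$H^0(N_u)\otimes\OO\to N_u$, which is a sum of copies of $\OO(-1)$. So
the second fundamental form
$T_{\mc C/X}\to\mathcal Hom(\mc F',f^*\mc F/\mc F')$ vanishes. Since the
general fiber of $f$ is irreducible, $\mc F'$ comes from a saturated
subsheaf of $\mc F$. A general free curve avoids any given subset of
codimension $2$, so this subsheaf destabilizes $\mc F$.

(ii) Let $\mc F$ be the pullback of $T_{\PP^r}(-1)$. It is globally
generated, with $c_1=H$, $2\ch_2=-H^2$ and $H^0(\mc F^\vee)=0$. A
destabilizing torsion-free quotient would be globally generated with
$c_1\leq0$, hence trivial. So $\mc F$ is stable.

Take a splitting flag of $f^*\mc F$, with relative degrees $a'_\alpha$.
By (i), $|a'_\alpha-e/r|\leq r$. By Lemma~\ref{lem-pos}(ii),
$\sum_{\alpha>j}H\cdot L_\alpha\geq0$, so
$\sum a'_\alpha H\cdot L_\alpha\leq a'_1h$. Then \eqref{eq-flag} and
Lemma~\ref{lem-line}(i) give
$$
\sum_\nu\delta_\nu\sum_\alpha(d_{\alpha\nu}-a'_\alpha\tau_\nu)^2
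\leq\Big(1+\frac{2a'_1}e-\frac1r\Big)h,
$$
where the $d_{\alpha\nu}$ are integers with
$\sum_\alpha d_{\alpha\nu}=m_\nu$. As $e\to\infty$, the coefficient of
$h$ tends to $(r+1)/r$. For fixed $m_\nu=m$, the minimum of the inner sum
over such integers tends to $\overline m(r-\overline m)/r$.
\end{proof}

\section{The Kodaira dimension}

\noindent
Each theorem is proved by assuming Hypothesis~\ref{hyp} and contradicting
Lemma~\ref{lem-pos}(i).

\begin{proof}[Proof of Theorem~\ref{thm-sub}]
In case (ii) the coefficient of $\Theta$ in Proposition~\ref{prop-I} is
$\leq0$, and the contradiction is immediate. In case (i),
$0\leq\kappa\leq i-16\sqrt s$, where $s=N+1$. By
Propositions~\ref{prop-I} and \ref{prop-II},
$$
-2\ch_2\leq\big[i(2k+1+2i-32\sqrt s)+6\sqrt s\,(3i+2k)\big]h
\leq(2i^2+2ik+12k\sqrt s)h .
$$
This is at most $i(2i+3k)h$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-comp}]
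The bundle $N_u$ is contained in the normal bundle $N_\PP$ of $u$ in
$\PP^N$. The twist $N_\PP(-e)$ is globally generated of degree $2e-2$. So
$$
\sum\max(0,a_\alpha-e)=h^0(N_u(-e-1))\leq h^0(N_\PP(-e-1))=2e-2 .
$$
Therefore $\sum\min(1,a_\alpha/e)\geq i-2$. Lemma~\ref{lem-g} gives
$G(m)\geq\frac23(i-2)\geq2$. If $e\geq2$, then
$b(m)\leq4-i(1-\frac1e)\leq0$ for all $1\leq m\leq e/2$. If $e=1$, there
are no $m_\nu$. In both cases Proposition~\ref{prop-comp} gives a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-small}]
Suppose there is a sequence of primitive components not of general type,
with $e\to\infty$. Since $N_u$ is a quotient of $u^*T_X$,
Lemma~\ref{lem-GM}(i) gives $a_\alpha\geq ie/n-n$. For large $e$ this is
at least $e/2n$. As $\langle t\rangle\leq\frac14$ and $n-1\geq2$, it
follows that $m(1-\frac me)(G(m)-2)\geq-n^2$. So
\begin{equation}\label{eq-large}
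b(m)\leq0\quad\text{for } m>m_0=8+2kn^2 .
\end{equation}

Pass to a subsequence along which $a_\alpha/e\to\sigma_\alpha$. Then
$\sum\sigma_\alpha=i$ and $\sigma_\alpha\geq i/n$, whence
$\sigma_\alpha\leq2i/n\leq i/2$. For fixed $m$, $G(m)$ and $b(m)$ tend to
$$
G_\infty(m)=\sum g_\infty(m\sigma_\alpha),\qquad
b_\infty(m)=4-m\big(i+k(G_\infty(m)-2)\big),
$$
where $g_\infty(t)=1-\langle t\rangle/t$. Note that $g_\infty(t)=t$ for
$t\leq1$ and $g_\infty(t)\geq\frac34$ for $t\geq1$.

If $mi\leq2$, then $G_\infty(m)=mi$. So $b_\infty(m)$ equals $k+3$ if
$mi=1$, and equals $2$ if $mi=2$. If $mi\geq3$, then
$G_\infty(m)\geq3(n-1)/n>2$, so $b_\infty(m)<4-mi$. Thus
$b_\infty(m)<0$ for $m\geq4$, and $b_\infty(m)\leq\frac23c$ for $m\leq3$.

Since $X\neq\PP^n$, $r=\dim|H|\geq5$. Lemma~\ref{lem-GM}(ii) then gives
$\Delta_1+\Delta_2+\Delta_3\leq(\frac32+o(1))h$. So
$\sum b(m_\nu)\delta_\nu\leq(c+o(1))h$. For large $e$,
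Proposition~\ref{prop-comp} contradicts the negativity of
$2\ch_2+(ik+c)H^2$.
\end{proof}

\medskip\noindent
The second part of the next lemma is the argument of Clemens, Ein and
Voisin, cf.\ \cite{Vo}.

\begin{lem}\label{lem-Nk}
If $i<n$, then $X$ satisfies $(\mathrm N_{n-i})$. If $Y\subset\PP^N$ is
homogeneous and $X$ is the intersection of $Y$ with very general
hypersurfaces, then $X$ satisfies $(\mathrm N_1)$.
\end{lem}

\begin{proof}
The bundle $T_X(n-i)=\Omega_X^{n-1}(n)$ is a quotient of the globally
generated bundle $\Omega^{n-1}_{\PP^N}(n)|_X$. This proves the first
statement.

For the second, let $A=\bigoplus H^0(\PP^N,\OO(d_j))$, and let
$\mc X\subset Y\times A$ be the universal intersection. Over $Y$ it is
the total space of $\bigoplus M_{d_j}$, where $M_d$ is the kernel of the
evaluation map of $\OO(d)$. Each $M_d(1)$ is globally generated, being a
quotient of a sum of copies of $\Omega_{\PP^N}(2)$. So
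$\mc E=T_{\mc X}|_X(1)$ is an extension of nef bundles, hence nef. Take
$X$ generic over a countable field of definition of $Y$. Then every
morphism $f$ from a smooth variety to $X$ spreads out to a family of such
morphisms, over a base \'etale over $A$. The cokernel of the differential
of the total map to $\mc X$ restricts to $\coker(df)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-ci}]
Take $k=1$. Then $2\ch_2+iH^2=\big(2(N+1)-\sum d_j(d_j+1)\big)H^2$, and
Theorem~\ref{thm-comp} gives one direction. For the other, the variety of
lines is smooth, with canonical bundle
$\OO\big(\frac12\sum d_j(d_j+1)-N-1\big)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-hyp}]
Here $i=N+1-d<d$, $k=d-2$ and $2\ch_2=-(d^2-d-i)H^2$. If $d\geq4i$, then
$d^2-d-i>i(2i+3k)$, which gives (i). Next,
$$
2\ch_2+ikH^2=-(d-1)(d-i)H^2 ,
$$
which gives (ii). The bundle $T_X$ is stable, \cite{PW}. If
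$i\leq4\leq n$, then $(d-1)(d-i)>c$, so Theorem~\ref{thm-small} applies.
This proves (iii) except for the quartic threefold, where $i=1$, $k=2$
and $2\ch_2+ikH^2=-9H^2$.

In that case argue as for Theorem~\ref{thm-small}. For large $e$, $u$ is
very free and \eqref{eq-large} holds. By Shen's theorem, \cite{Sh}, on a
Fano threefold of Picard number $1$ other than $\PP^3$, the general
member of every component of very free rational curves has
$a_1-a_2\leq1$. So $\sigma_1=\sigma_2=\frac12$. Hence $b_\infty(m)$
equals $5,2,3,0,1$ for $m=1,\dots,5$, and is negative for $m\geq6$.
Lemma~\ref{lem-GM}(ii), with $r=4$ and with $r=3$, gives
$$
\Delta_1+\Delta_2+\Delta_3+\Delta_5\leq(\tfrac53+o(1))h,\qquad
\Delta_4\leq(2+o(1))h .
$$
Proposition~\ref{prop-comp} now gives $0\leq(-9+\frac{25}3+o(1))h$, which
is false for large $e$.
\end{proof}

\end{document}
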